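\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Par}{\mathcal{P}ar}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pdeg}{pardeg}
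\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Parabolic bundles and cyclic quotient singularities]{The effective cone of the moduli space of parabolic bundles on a rational curve and cyclic quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the effective cone of the moduli space of rank $r$ parabolic bundles on $\PP^1$ with $n$ parabolic points. We show that a natural class of its faces is in bijection with the components of the deformation spaces of cyclic quotient surface singularities of multiplicity $r$. For $r\ge4$ and $n\to\infty$, almost all extremal rays come from Wahl singularities, and we obtain the exact asymptotic number of rays. The level of such a ray is the index of the singularity. It follows that the algebra of $\SL_r$-conformal blocks needs generators of level exponential in $r$. We prove that this already happens for three points, and we bound the levels of all extremal rays from above.
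\end{abstract}

\maketitle

\section{Introduction}

Mori's program for a moduli space starts with its cone of effective divisors. Let $\cM(\vec a)$ be the moduli space of semistable parabolic bundles of rank $r$ and degree $0$ on $\PP^1$, with complete flags at $n$ points. Assume that the weight $\vec a$ is general and that $\cM(\vec a)$ has the maximal Picard number $(r-1)n+1$. For $r=2$, Moon and Yoo proved that $\Eff(\cM(\vec a))$ has $2^{n-1}$ extremal rays, all spanned by conformal blocks of level one (\cite{MY16}).

In higher rank, the birational models and the facets of the cone are understood. The space $\cM(\vec a)$ is a Mori dream space whose Cox ring is the algebra of $\SL_r$-conformal blocks (\cite{MY21}). Its effective cone is the cone over the polytope
\[
\Delta(r,n)=\{(C_1,\dots,C_n)\mid A_1\cdots A_n=1\text{ for some }A_j\in C_j\},
\]
where the $C_j$ are conjugacy classes of $\SU(r)$, and the inequalities defining $\Delta(r,n)$ come from quantum Schubert calculus (\cite{AW98,Bel01}). The extremal rays, which are the vertices of $\Delta(r,n)$, are harder to see. For $r=3$ they still have level one (\cite{Man13}), but an example of Thaddeus shows that this fails for $r=4$ (see \cite{Bel22}). Belkale gave an inductive procedure that produces all vertices and related them to rigid local systems (\cite{Bel22}). Belkale and Kiers extended the procedure to other groups (\cite{BK23}).

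\subsection{The main results of the paper}

We study the two quantities that the rank two theorem computes: the number of extremal rays and their levels. Both turn out to be governed by the deformation theory of surface singularities.

The cyclic quotient singularity $\frac1N(1,Q)$, with $0<Q<N$ coprime, is encoded by the continued fraction
\[
\frac{N}{N-Q}=[b_1,\dots,b_{r-1}]=b_1-\cfrac{1}{b_2-\cdots},\qquad b_q\ge2,
\]
and $r$ is its multiplicity. We regard different pairs $(N,Q)$ as different singularities. A \textbf{Wahl singularity} of index $\ell$ is one of the form $\frac1{\ell^2}(1,\ell c-1)$ with $0<c<\ell$ coprime. For $b=(b_1,\dots,b_{r-1})$, put $w(b)=\prod(\nu+1)!$, where $\nu$ runs over the lengths of the maximal strings of consecutive $2$'s in $b$.

\begin{theorem}\label{thm:count}
A vertex of $\Delta(r,n)$ has at most $r-1$ non-central coordinates. The number of vertices, and so the number of extremal rays of $\Eff(\cM(\vec a))$, is $r^{n-1}P_r(n)$ for a polynomial $P_r$. We have $P_2=P_3=1$. For $r\ge4$,
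\[
P_r(n)=\Big(\sum_b\frac1{w(b)}\Big)n^{r-1}+O(n^{r-2}),
\]
where the sum runs over the $2^{r-4}$ Wahl singularities of multiplicity $r$.
\end{theorem}

For instance $P_4(n)=1+\frac14\binom n3$, and the leading coefficients of $P_5$ and $P_6$ are $\frac1{12}$ and $\frac{11}{60}$.

Theorem \ref{thm:count} comes from a correspondence that covers faces of every dimension. We call a point $(C_1,\dots,C_n)\in\Delta(r,n)$ \textbf{toral} if each $C_j$ has exactly two eigenvalues, and every solution $(A_1,\dots,A_n)$ is a direct sum of $r$ distinct one-dimensional representations. A \textbf{toral face} is a face with a toral point in its relative interior. A \textbf{symmetry} of $\Delta(r,n)$ permutes the $C_j$ and multiplies them by central elements with product $1$. The \textbf{level} of a rational point of $\Delta(r,n)$ is the least level of a nonzero conformal block on the corresponding ray.

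\begin{theorem}\label{thm:faces}
Fix $r\ge2$. There is a bijection between
\begin{enumerate}
\item toral faces of the polytopes $\Delta(r,n)$, $n\ge1$, up to symmetry, and
\item pairs of a cyclic quotient singularity of multiplicity $r$ and an irreducible component of its reduced versal deformation space.
\end{enumerate}
If the smoothing over the component has Milnor number $\mu$, then $n=r-1+\mu$ and the face is a simplex of dimension $\mu$. The toral vertices correspond to the Wahl singularities, and the level of the vertex equals the index of the singularity.
\end{theorem}

The third result concerns the largest level $\Lambda(r,n)$ of a vertex of $\Delta(r,n)$. Let $F_1=F_2=1,F_3=2,\dots$ be the Fibonacci numbers, let $\varphi=(1+\sqrt5)/2$, and let $\psi=1.324\ldots$ be the real root of $x^3=x+1$.

\begin{theorem}\label{thm:level}
Let $r\ge4$ and $n\ge3$.
\begin{enumerate}
\item If $n\ge r-1$, there is a vertex of level $F_{r-1}$ at which each $C_j$ has at most two eigenvalues.
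\item Every vertex at which each $C_j$ has at most two eigenvalues has level less than $\varphi^r$.
\item $\psi^{r-5}\le\Lambda(r,n)\le\min\{2n,\ 2+4\log r\}^{r/2}$.
\end{enumerate}
\end{theorem}

By (1), the bound in (2) is sharp up to a constant factor. By (3), $\log\Lambda(r,n)$ has exact order $r$ for each fixed $n\ge3$.

\begin{corollary}\label{cor:main}
Let $r\ge4$.
\begin{enumerate}
\item Every homogeneous generating set of the algebra of $\SL_r$-conformal blocks on $\PP^1$ with $n\ge3$ points contains an element of level at least $\psi^{r-5}$. If $n\ge r-1$, it contains an element of level at least $F_{r-1}$.
\item Consider the irreducible rigid unitary local systems on $\PP^1$ minus any finite set, whose local monodromies have order dividing $r$. Their largest rank lies between $F_{r-1}$ and $(2+4\log r)^{r/2}$.
\end{enumerate}
\end{corollary}

When $n$ is unbounded and the classes are arbitrary, our upper and lower bounds do not match. We leave the following question open.

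\begin{question}
Is $\Lambda(r,n)<\varphi^r$ for all $r$ and $n$?
\end{question}

Several ingredients have precedents. The ordering of stable factors in Section \ref{sec:stable} is the parabolic form of an idea of Derksen and Weyman for quivers (\cite{DW11}). Passing from an exceptional sequence of line bundles to its consecutive differences, and the blow-up operation of Section \ref{sec:chains}, are modelled on the toric systems and augmentations of Hille and Perling (\cite{HP11}). Chains of lattice vectors like those in Proposition \ref{prop:classify} occur in the work of de Jong and van Straten (\cite{dJvS98}) and of Lisca (\cite{Lis07}). As far as we know, their relation to $\Delta(r,n)$ has not been observed before.

\subsection{Outline of the proof}

At any point of $\Delta(r,n)$ there is a polystable bundle whose distinct stable factors $E_1,\dots,E_s$ can be ordered so that $\chi(E_k,E_i)=0$ for $i<k$. At a vertex, their classes span a hyperplane, and the level divides a determinant formed from their flag multiplicities.

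Suppose that the $E_i$ are line bundles and each flag has two steps. Then $E_i$ defines a vertex $y_i$ of the cube $\{0,1\}^n$. The vanishing of Euler characteristics says that the vectors $y_{i+1}-y_i$ have a tridiagonal Gram matrix, with $-1$ next to the diagonal. The diagonal is the continued fraction of a singularity. Deleting the coordinates in which the sequence $y_i$ changes only once leaves a continued fraction representing zero. By the theorem of Christophersen and Stevens, such continued fractions index the components of the deformation space.

For stable factors of higher rank the Gram matrix is still tridiagonal, and this gives the bound $\varphi^r$. For longer flags we instead bound the total length of the path $y_1,\dots,y_s$ by counting how often it returns to an earlier step of a flag.

\subsection{Structure of the paper}

Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:stable} relates faces to ordered stable factors, and Section \ref{sec:chains} classifies the sequences of line bundles that occur. Theorems \ref{thm:count} and \ref{thm:faces} are proved in Section \ref{sec:faces}. Theorem \ref{thm:level} and Corollary \ref{cor:main} are proved in Section \ref{sec:level}.

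\subsection*{Notation and conventions}

We work over $\CC$ and fix distinct points $x_1,\dots,x_n\in\PP^1$. The index $j$ always refers to these points. The center of $\SU(r)$ is denoted by $Z$. Logarithms are natural.

\section{Preliminaries}\label{sec:prelim}

\subsection{Parabolic bundles and the Euler form}

Fix a \textbf{type} $p=(p_1,\dots,p_n)$ with $p_j\ge1$. A \textbf{bundle of type $p$} is a vector bundle $E$ on $\PP^1$ with flags
\[
E|_{x_j}=V_{j,1}\supseteq\dots\supseteq V_{j,p_j}\supseteq V_{j,p_j+1}=0.
\]
Its multiplicities are $\mu_{j,t}(E)=\dim V_{j,t}/V_{j,t+1}\ge0$, and morphisms are required to preserve the flags. These objects are the vector bundles on a weighted projective line. The category of coherent sheaves on that line is hereditary, and an indecomposable sheaf of nonzero rank is a vector bundle (\cite{GL87}).

The \textbf{class} of $E$ consists of its rank, its degree and the $\mu_{j,t}(E)$ with $t\ge2$. It lies in a lattice $K$ of rank $2+\sum(p_j-1)$. Let $\delta\in K$ be the class with degree $1$ and all other entries $0$. Bundles of a given class form a smooth irreducible stack. The Euler form is
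\begin{equation}\label{eq:euler}
\begin{split}
\chi(E,F)={}&\rk E\rk F+\rk E\deg F-\rk F\deg E\\
&-\sum_j\sum_{t>t'}\mu_{j,t}(E)\mu_{j,t'}(F).
\end{split}
\end{equation}
In particular $\chi(E,\delta)=\rk E$.

A line bundle $L$ of type $p$ is determined by its degree and by the indices $t_j(L)$ for which $\mu_{j,t_j(L)}(L)=1$. Line bundles generate $K$. The sheaf of morphisms from $L$ to $L'$ is $\cO(\chi(L,L')-1)$. Hence $\chi(L,L')=0$ implies $\Hom(L,L')=\Ext^1(L,L')=0$.

A \textbf{weight} is a collection $\alpha$ of real numbers $0=\alpha_{j,1}\le\dots\le\alpha_{j,p_j}\le1$. It is \textbf{strict} if all these inequalities are strict. Put $\pdeg=\deg+\sum\alpha_{j,t}\mu_{j,t}$. For a fixed class $e$ of rank $r$, put
\[
\theta_\alpha=\pdeg-\frac{\pdeg e}{r}\,\rk\ \colon K\to\RR .
\]
Then $\theta_\alpha(\delta)=1$ and $\theta_\alpha(e)=0$. Every functional with these two properties has this form, for unique real numbers $\alpha_{j,t}$ with $\alpha_{j,1}=0$. A bundle of class $e$ is \textbf{semistable} if $\theta_\alpha\le0$ on all of its subbundles.

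\subsection{The effective cone}

Let $\fA=\{0=a_1\le\dots\le a_r\le1\}$. This simplex parametrizes the conjugacy classes of $\SU(r)$: the point $a$ corresponds to the class $C(a)$ with eigenvalues $\exp(2\pi\sqrt{-1}(a_t-\bar a))$, where $\bar a$ is the mean of the $a_t$. The center $Z$ acts by cyclically permuting the $r$ \textbf{gaps} $a_2-a_1,\dots,a_r-a_{r-1},1-a_r$.

For $d\in\ZZ/r$, put $\zeta_d=\exp(2\pi\sqrt{-1}d/r)$. Let $\Delta_d\subset\fA^n$ be the set of $\vec a$ such that $A_1\cdots A_n=\zeta_d$ for some $A_j\in C(a_j)$. Thus $\Delta_0=\Delta(r,n)$. The group $Z^n$ acts on $\bigsqcup_d\Delta_d$ by affine maps, which we call \textbf{translations}, and it permutes the $\Delta_d$ transitively. For a rational point $\vec a\in\Delta_d$, let $\ell(\vec a)$ be the order of $\zeta_d^{-1}A_1\otimes\dots\otimes A_n$. It is invariant under translations.

A class $e$ is \textbf{sincere} if all its multiplicities are positive. Let $e$ be sincere, of rank $r$ and degree $d$. Repeating $\alpha_{j,t}$ exactly $\mu_{j,t}(e)$ times identifies the set of weights with a face of $\fA^n$. Every point of $\bigsqcup\Delta_d$ has a translate in which each last gap is positive, and such a translate comes from a strict weight for a sincere class. The eigenvalues of $\zeta_d^{-1}A_1\otimes\dots\otimes A_n$ are the numbers $\exp(2\pi\sqrt{-1}\theta_\alpha(L))$ for line bundles $L$. Therefore
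\begin{equation}\label{eq:level}
\ell(\alpha)=\min\{\ell>0\mid \ell\,\theta_\alpha(K)\subset\ZZ\}.
\end{equation}

Let $\Par$ be the stack of $\SL_r$-bundles on $\PP^1$ with complete flags at the $x_j$. Line bundles on $\Par$ are indexed by a level $\ell$ and $n$ weights $\lambda_j$ of $\SL_r$, and their sections form the algebra of conformal blocks.

\begin{theorem}[\cite{MS80,Pau96,AW98,Bel01,Bel08}]\label{thm:known}\
\begin{enumerate}
\item $\Delta_d$ is a rational polytope. It consists of the weights for which a general bundle of degree $d$ with complete flags is semistable.
\item For a strict weight, conjugacy classes of solutions $(A_1,\dots,A_n)$ correspond to polystable bundles, and irreducible summands correspond to stable factors. For a strict rational weight these form an irreducible projective moduli space. When $d=0$, it is the $\mathrm{Proj}$ of the algebra of conformal blocks on the ray through the weight.
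\item For $\ell>0$, the line bundle $(\ell;\lambda_1,\dots,\lambda_n)$ has a nonzero section if and only if $\vec a=(\lambda_j/\ell)$ lies in $\Delta(r,n)$ and $\ell(\vec a)$ divides $\ell$.
\end{enumerate}
\end{theorem}

By (3), $\ell(\vec a)$ is the level defined in the introduction.

\subsection{Cyclic quotient singularities}

For $k=(k_1,\dots,k_{r-1})\in\ZZ^{r-1}$, let $M(k)$ be the tridiagonal matrix with diagonal $k$ and with $-1$ next to the diagonal. Its rank is at least $r-2$. It is positive definite if all $k_q\ge2$. We call $k$ a \textbf{zero chain} if $M(k)$ is positive semidefinite and singular. The zero chains of length at most three are $(0)$, $(1,1)$, $(1,2,1)$ and $(2,1,2)$.

A zero chain of length at least two has positive entries, and one of them equals $1$. To \textbf{blow down} this entry is to delete it and subtract $1$ from its neighbours. The matrix of the result is a Schur complement of $M(k)$, so the result is again a zero chain. Hence every zero chain blows down to $(0)$.

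\begin{theorem}[\cite{Chr91,Ste91}; see also \cite{KSB88,NPP10}]\label{thm:CS}
Let $N/(N-Q)=[b_1,\dots,b_{r-1}]$, so that $N=\det M(b)$. The irreducible components of the reduced versal deformation space of $\frac1N(1,Q)$ correspond to the zero chains $k$ with $k_q\le b_q$ for all $q$. Each is a smoothing component, with Milnor number $\sum(b_q-k_q)-1$. A component with Milnor number zero exists exactly for the Wahl singularities.
\end{theorem}

\section{Stable factors and faces}\label{sec:stable}

\begin{definition}
A sequence of bundles $E_1,\dots,E_s$ of type $p$ is \textbf{semiorthogonal} if $\chi(E_k,E_i)=0$ for all $i<k$.
\end{definition}

\begin{lemma}\label{lem:order}
Let $\alpha\in\Delta_d$ be a strict weight for a sincere class $e$. There is a polystable bundle of class $e$ whose distinct stable factors form a semiorthogonal sequence in some order.
\end{lemma}

\begin{proof}
Choose a polystable bundle of class $e$ with the least number of stable factors, counted with multiplicity. There are no nonzero maps between distinct factors. So it suffices to exclude a cycle of distinct factors $G_1,\dots,G_c$, $c\ge2$, with nonzero classes $\xi_i\in\Ext^1(G_i,G_{i+1})$ for all $i\in\ZZ/c$.

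Suppose that there is such a cycle, and put $G=\bigoplus G_i$. Since the stack of bundles is smooth, $G$ deforms over a smooth pointed curve with Kodaira--Spencer class $\xi=\sum\xi_i$. The general member of the family is semistable. We claim that it is stable, which contradicts minimality.

If it is not stable, it has a proper nonzero subbundle on which $\theta_\alpha$ vanishes. Only finitely many classes of such subbundles are possible. Hence a component of a relative Quot scheme surjects onto the curve. Over the base point it gives a proper nonzero subsheaf $G'\subset G$ with $\theta_\alpha(G')=0$, and $G'$ must be the sum of some of the $G_i$. Since $\Hom(G',G/G')=0$, the Quot scheme is unramified over the curve at $G'$. It has a dominant component through $G'$, so it is \'etale there. Thus $G'$ extends to the first order deformation, and the image of $\xi$ in $\Ext^1(G',G/G')$ is zero. But $G_i\subset G'$ and $G_{i+1}\not\subset G'$ for some $i$, so this image is nonzero.
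\end{proof}

\begin{proposition}\label{prop:vertex}
Let $\alpha$ be a strict weight for a sincere class $e$, and suppose that it is a vertex of $\Delta_d$. Put $m=\sum(p_j-1)$ and $s=m+1$.
\begin{enumerate}
\item The stable factors of every polystable bundle of class $e$ span the hyperplane $\ker\theta_\alpha\subset K_\RR$. In particular $m\le r-1$.
\item There is a semiorthogonal sequence of stable bundles $E_1,\dots,E_s$, of ranks $\rho_i$ with $\sum\rho_i\le r$, that is a basis of $\ker\theta_\alpha$.
\item Put $y_i=(\mu_{j,t}(E_i)/\rho_i)_{j,\,t\ge2}\in\RR^m$ and $u_i=y_{i+1}-y_i$. Then
\[
\ell(\alpha)\le D:=\rho_1\cdots\rho_s\,|\det(u_1,\dots,u_m)|.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
If the factors do not span, a nonzero functional $\eta$ vanishes on them and on $\delta$. For small $\epsilon$, the functionals $\theta_\alpha\pm\epsilon\eta$ come from two distinct strict weights with midpoint $\alpha$. Stability is open in the weight, so the factors remain stable, and they still have equal slopes. Both weights therefore lie in $\Delta_d$, which is impossible at a vertex. Since $\dim\ker\theta_\alpha=m+1$ and there are at most $r$ factors, (1) follows.

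For (2), choose a basis among the factors given by Lemma \ref{lem:order}. The functional $x\mapsto\det(x,E_1,\dots,E_s)$ is integral on $K$ and vanishes on $\ker\theta_\alpha$. Its value on $\delta$ is $\pm D\ne0$, so it equals $\pm D\theta_\alpha$. Now (3) follows from \eqref{eq:level}.
\end{proof}

In the other direction, semiorthogonal sequences of line bundles define faces.

\begin{lemma}\label{lem:face}
Let $L_1,\dots,L_r$ be a semiorthogonal sequence of line bundles such that $E=\bigoplus L_i$ is sincere, of degree $d$. The weights for which all $L_i$ have the same parabolic degree form a face $\Phi$ of $\Delta_d$, possibly empty. For a strict rational weight in $\Phi$, the bundle $E$ is the only polystable bundle of its class.
\end{lemma}

\begin{proof}
Filter $E$ by the subbundles $E^q=L_{q+1}\oplus\dots\oplus L_r$. The deformations and obstructions of this filtration, relative to those of $E$, are built from $\Hom(L_k,L_i)$ and $\Ext^1(L_k,L_i)$ with $i<k$. These groups vanish. So the map from the stack of filtered bundles to the stack of bundles is \'etale at this point, and a general bundle in the class of $E$ has a filtration with the same quotients $L_i$.

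Let $\Psi$ be the face of $\fA^n$ formed by the weights for the class of $E$. By Theorem \ref{thm:known}(1), the affine inequalities $\theta_\alpha(E^q)\le0$ hold on the face $\Delta_d\cap\Psi$ of $\Delta_d$. They are all equalities exactly when $\alpha\in\Phi$. Diagonal matrices show that $\Phi\subset\Delta_d$. Hence $\Phi$ is a face.

For a strict rational weight in $\Phi$, a general bundle is S-equivalent to $E$. The moduli space is irreducible, so it is a point.
\end{proof}

\section{Sequences of line bundles and continued fractions}\label{sec:chains}

\subsection{The Gram matrix}

Suppose that all $p_j\le2$, and discard the points with $p_j=1$. Let $E_1,\dots,E_s$ be semiorthogonal, of ranks $\rho_i$, and define $y_i$ and $u_i$ as in Proposition \ref{prop:vertex}. Put $\nu_i=\deg E_i/\rho_i$. By \eqref{eq:euler},
\[
\gamma_{ik}:=\frac{\chi(E_i,E_k)}{\rho_i\rho_k}=1+\nu_k-\nu_i-\sum_jy_{ij}+y_i\cdot y_k .
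\]
Every term except the last depends on at most one of $i$ and $k$. Hence
\[
u_k\cdot u_i=\gamma_{k+1,i+1}-\gamma_{k+1,i}-\gamma_{k,i+1}+\gamma_{k,i}.
\]
Since $\gamma_{ki}=0$ for $k>i$, we obtain
\begin{equation}\label{eq:gram}
\begin{gathered}
|u_i|^2=\gamma_{ii}+\gamma_{i+1,i+1}-\gamma_{i,i+1},\qquad u_{i-1}\cdot u_i=-\gamma_{ii},\\
u_i\cdot u_k=0\quad\text{for }|i-k|\ge2 .
\end{gathered}
\end{equation}

Now let $L_1,\dots,L_r$ be a semiorthogonal sequence of line bundles of type $(2,\dots,2)$ with sincere sum. Then $y_i\in\{0,1\}^n$ and $\gamma_{ii}=1$. The Gram matrix of $u_1,\dots,u_{r-1}$ is $M(b)$, where
\begin{equation}\label{eq:b}
b_q=|u_q|^2=2-\chi(L_q,L_{q+1}).
\end{equation}
Call the point $x_j$ \textbf{simple} if the sequence $y_{1j},\dots,y_{rj}$ changes value exactly once. Let $v_q$ be the vector obtained from $u_q$ by deleting the coordinates of the simple points, and put $k_q=|v_q|^2$.

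\begin{proposition}\label{prop:classify}
Exactly $r-2$ points are not simple, and $k$ is a zero chain. Moreover $n=r-2+\sum(b_q-k_q)$. The pair $(b,k)$ determines $u_1,\dots,u_{r-1}$ up to a signed permutation of the coordinates.
\end{proposition}

\begin{proof}
Let $n_j$ be the number of changes in the $j$-th coordinate. Sincerity gives $n_j\ge1$. We have $\sum n_j=\sum b_q$, and the number of odd $n_j$ is
\[
|y_r-y_1|^2=\Big|\sum u_q\Big|^2=\sum b_q-2(r-2).
\]
Hence $\sum\lfloor n_j/2\rfloor=r-2$, and at most $r-2$ points are not simple. A simple coordinate occurs in only one $u_q$, so the Gram matrix of the $v_q$ is $M(k)$. This matrix has rank at least $r-2$. So exactly $r-2$ points are not simple, and $M(k)$ is semidefinite and singular. The number of simple coordinates occurring in $u_q$ is $b_q-k_q$.

It remains to show that $r-1$ vectors in $\ZZ^{r-2}$ with Gram matrix $M(k)$ are unique up to a signed permutation. This is trivial for $r=2$. For $r\ge3$, fix $q$ with $k_q=1$. After a signed permutation, $v_q$ is the last basis vector. The last coordinate of any other $v_i$ is then $-1$ if $|i-q|=1$, and $0$ otherwise. Deleting $v_q$ and the last coordinate leaves a system of vectors for the blow-down of $k$, and induction applies.
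\end{proof}

\subsection{Blowing up}\label{ssec:blowup}

Let the type be arbitrary. A semiorthogonal sequence of line bundles $L_1,\dots,L_h$ is \textbf{full} if it is a $\ZZ$-basis of $K$. For example, $(\cO,\cO(1))$ is full of type $(1,\dots,1)$.

Choose a member $L_q$ and a point $x_j$, and put $\tau=t_j(L_q)$. Increase $p_j$ by one by splitting the index $\tau$ into two consecutive indices $\tau^-<\tau^+$. If $i\ne q$ and $t_j(L_i)=\tau$, give $L_i$ the index $\tau^+$ when $i<q$, and the index $\tau^-$ when $i>q$. Replace $L_q$ by the two line bundles $L^-,L^+$, in this order, where $L^\pm$ has index $\tau^\pm$ at $x_j$ and otherwise agrees with $L_q$. All degrees are unchanged. We call the new sequence the \textbf{blow-up of $L_q$ at $x_j$}.

By \eqref{eq:euler}, we have $\chi(L^+,L^-)=0$, and the Euler characteristic from a later to an earlier member is unchanged for every other pair. The old lattice is the quotient of the new one by $L^+-L^-$. So the blow-up of a full sequence is full.

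For type $(2,\dots,2)$, let $\sigma_j\in K$ be the class with $\mu_{j,2}=1$ and all other entries $0$. The two gaps at $x_j$ are then $\pdeg\sigma_j$ and $\pdeg(\delta-\sigma_j)$.

\begin{lemma}\label{lem:exist}
Let $k$ be a zero chain of length $r-1$. There is a full sequence $L_1,\dots,L_r$ of type $(2,\dots,2)$ on $r-2$ points whose vectors $u_q$ have Gram matrix $M(k)$, and which has the following properties. Put $\omega_q=L_{q+1}-L_q\in K$.
\begin{enumerate}
\item $\delta=\sum m_q\omega_q$ with positive integers $m_q$. Moreover $m_1=m_{r-1}=1$ and $k_qm_q=m_{q-1}+m_{q+1}$, where $m_0=m_r=0$.
\item Each of the classes $\sigma_j$ and $\delta-\sigma_j$ equals $\sum h_q\omega_q$ with all $h_q\ge0$, and $h_q>0$ for some $q$ with $k_q=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=(0)$ take $(\cO,\cO(1))$. Blowing up $L_q$ at a new point, with class $\sigma$, replaces $\omega_{q-1},\omega_q$ by
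\[
\omega_{q-1}-\sigma,\quad\sigma,\quad\omega_q-\sigma .
\]
Here the first or last term is omitted if $L_q$ is the first or last member. This inverts a blow-down of chains, so every zero chain is reached.

In the expansion of an old class, the coefficient of the new vector $\sigma$ is the sum of the coefficients of its neighbours. This preserves the nonnegativity in (2), the positivity of the $m_q$, and $m_1=m_{r-1}=1$. The new class $\delta-\sigma$ has nonnegative coefficients because $m_{q-1}+m_q\ge1$. The recursion in (1) follows from $\sum m_qu_q=0$.

Finally, in (2) the vector $\sum h_qu_q$ has length $1$. If $k_q\ge2$ whenever $h_q\ne0$, its squared length would be at least $\sum_{q=0}^{r-1}(h_{q+1}-h_q)^2\ge2$, where $h_0=h_r=0$.
\end{proof}

\subsection{Wahl singularities}

A pair $(b,k)$ in Theorem \ref{thm:CS} has Milnor number zero exactly when $k$ has a single entry $k_q=1$, all its other entries are at least $2$, and $b$ is obtained by raising $k_q$ to $2$. This forces $r\ge4$. The next lemma is standard, and we include the short proof.

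\begin{lemma}\label{lem:wahl}
For such a pair, $m_q\ge2$ and $\det M(b)=m_q^2$, so $m_q$ is the index of the singularity. The chain $b$ determines $k$. For each $r\ge4$ there are $2^{r-4}$ such pairs, and the largest index is $F_{r-1}$.
\end{lemma}

\begin{proof}
The sequence $m_0,\dots,m_r$ is convex at every interior index other than $q$. If $q=1$, then $m_1=m_2\le\dots\le m_r=0$, which is false. Likewise $q\ne r-1$. Hence $m_q=m_{q-1}+m_{q+1}\ge2$.

By the recursion, $m_q=\det M(b_1,\dots,b_{q-1})=\det M(b_{q+1},\dots,b_{r-1})$. As $\det M(k)=0$, expansion along row $q$ gives $\det M(b)=m_q^2$. The determinants $\det M(b_1,\dots,b_i)$ increase strictly with $i$, so $b$ determines $q$, and hence $k$.

For $r=4$ we have $k=(2,1,2)$ and $m=(1,2,1)$. Let $r\ge5$. In the blow-down of $k$, only the two former neighbours of $k_q$ can equal $1$. They cannot both equal $1$, since two adjacent $1$'s give a kernel vector supported at those two places. So the blow-down again has a single $1$. Conversely, a chain with a single $1$ has exactly two blow-ups of the same kind, one on each side of the $1$. They replace the triple $(x,x+z,z)=(m_{q-1},m_q,m_{q+1})$ by $(x,2x+z,x+z)$ or by $(x+z,x+2z,z)$. The count and the maximum follow by induction.
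\end{proof}

\section{Toral faces and the number of extremal rays}\label{sec:faces}

In this section the type is $(2,\dots,2)$, and we write $\alpha_j$ for $\alpha_{j,2}$. For a strict weight, $a_j$ has two positive gaps. So exactly two elements of $Z$ translate $a_j$ to a point whose last gap is positive. One is the identity. The other acts on weights and line bundles by the \textbf{flip}
\[
\alpha_j\mapsto1-\alpha_j,\qquad y_{ij}\mapsto1-y_{ij},\qquad\deg L_i\mapsto\deg L_i+y_{ij}.
\]
The flip preserves $\chi$ and the differences of parabolic degrees. It changes the sign of the $j$-th coordinate of every $u_q$.

\begin{proposition}\label{prop:simplex}
Let $k$ be a zero chain of length $r-1$, and let $b_q\ge\max\{k_q,2\}$ for all $q$. There is a semiorthogonal sequence of line bundles with invariants $(b,k)$ whose face $\Phi$ is toral. It is a simplex with $b_q-k_q$ vertices of level $m_q$ for each $q$. Its relative interior is the set of its strict weights.
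\end{proposition}

\begin{proof}
Start with the sequence of Lemma \ref{lem:exist}, and call its $r-2$ points old. For each $q$, add a set $J_q$ of $b_q-k_q$ new points. For $j\in J_q$, put $y_{ij}=1$ if $i\le q$ and $y_{ij}=0$ if $i>q$. By \eqref{eq:euler} the sequence remains semiorthogonal, and its sum is sincere. The new points are simple, so by Proposition \ref{prop:classify} the old points are not. Thus the invariants are $(b,k)$.

Let $\vartheta$ be the parabolic degree computed with the old points only. The $L_i$ have equal parabolic degrees if and only if
\begin{equation}\label{eq:balance}
\vartheta(\omega_q)=\sum_{j\in J_q}\alpha_j\qquad(1\le q\le r-1).
\end{equation}
The $\omega_q$ form a $\ZZ$-basis of the rank zero part of the old lattice. So \eqref{eq:balance} determines the old weights from the new ones, subject only to $\vartheta(\delta)=1$. This condition reads
\begin{equation}\label{eq:simplex}
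\sum_q\sum_{j\in J_q}m_q\alpha_j=1 .
\end{equation}
If the new weights are nonnegative and satisfy \eqref{eq:simplex}, they are at most $1$, and the old weights lie in $[0,1]$ by Lemma \ref{lem:exist}(2). Hence $\Phi$ is the simplex of nonnegative solutions of \eqref{eq:simplex}.

At a vertex, $\alpha_j=1/m_q$ for one $j\in J_q$, and the other new weights vanish. Then $m_q\theta_\alpha$ is integral on the rank zero classes, vanishes on $L_1$, and takes the value $1$ on $\sigma_j$. So the level is $m_q$ by \eqref{eq:level}.

The relative interior of $\Phi$ is the locus where all new weights are positive. There they are also less than $1$; if there is only one new point, this follows from $m_q\ge2$ in Lemma \ref{lem:wahl}. Since $J_q\ne\emptyset$ whenever $k_q=1$, Lemma \ref{lem:exist}(2) shows that the old weights lie in $(0,1)$. So the relative interior is the set of strict weights.

Finally, for $i<i'$ we have
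\begin{equation}\label{eq:dist}
2-\chi(L_i,L_{i'})=|y_{i'}-y_i|^2=2+\sum_{i\le q<i'}(b_q-2).
\end{equation}
So the $L_i$ are distinct. By Lemma \ref{lem:face} and Theorem \ref{thm:known}(2), the rational points in the relative interior of $\Phi$ are toral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:faces}]
Faces of $\Delta(r,n)$ up to symmetry are the same as faces of $\bigsqcup_d\Delta_d$ up to translations and permutations of the points. Take a toral point and translate it to a strict weight $\alpha$. Lemma \ref{lem:order} gives a semiorthogonal sequence $L_1,\dots,L_r$ of distinct line bundles with equal parabolic degrees. There are no nonzero maps between them, so $b_q\ge2$ by \eqref{eq:b}. Proposition \ref{prop:classify} gives a zero chain $k$ with $k_q\le b_q$.

The vectors $u_q$ determine the $y_i\in\{0,1\}^n$, because no coordinate is constant. The equations $\chi(L_{i+1},L_i)=0$ then determine the degrees up to a common constant. So by Proposition \ref{prop:classify}, after flips, a permutation of the points and a common twist, our sequence is the one in Proposition \ref{prop:simplex}. The weight $\alpha$ is strict, so it lies in the relative interior of that simplex. Hence every toral face arises from a pair $(b,k)$, and every pair occurs.

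We must check that the face determines $(b,k)$. By Lemma \ref{lem:face}, it determines the set of the $L_i$ up to flips and a common twist, and these operations preserve $(b,k)$. Divide the $L_i$ into blocks, with $L_q$ and $L_{q+1}$ in the same block when $b_q=2$. By \eqref{eq:dist}, the semiorthogonal orders are exactly those obtained by permuting within the blocks. In particular, there are $w(b)$ of them. If $b_q=2$, exchanging $L_q$ and $L_{q+1}$ replaces $u_q$ by $-u_q$ and $u_{q\pm1}$ by $u_{q\pm1}+u_q$. This is the reflection in $u_q$. As $|u_q|^2=2$, it is a signed permutation of the coordinates, and so it preserves $(b,k)$.

Now apply Theorem \ref{thm:CS}. The simplex has $\sum(b_q-k_q)=\mu+1$ vertices, and $n=r-1+\mu$. The last assertion follows from Lemma \ref{lem:wahl}.
\end{proof}

\begin{example}
The singularity $\frac14(1,1)$ has $b=(2,2,2)$ and two components. The chain $(1,2,1)$ has Milnor number $1$ and gives an edge of $\Delta(4,4)$. The chain $(2,1,2)$ gives a vertex of $\Delta(4,3)$ of level $2$, whose solution is the regular representation of the Klein four-group.

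The singularity $\frac19(1,2)$ has $b=(2,2,2,3)$, and $k=(2,2,1,3)$ gives a vertex of $\Delta(5,4)$ of level $3$. Up to scalars, its solution is
\[
\diag(\zeta^2,1,1,1,\zeta^2),\ \ \diag(\zeta,1,\zeta,\zeta,1),\ \ \diag(\zeta,\zeta,1,\zeta,1),\ \ \diag(\zeta,\zeta,\zeta,1,1),
\]
where $\zeta=\exp(2\pi\sqrt{-1}/3)$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The first assertion follows from Proposition \ref{prop:vertex}(1). For $m\ge1$, let $V_m$ be the number of vertices of $\Delta(r,m)$ with no central coordinate. Fixing $n-m$ coordinates at central values defines a face of $\Delta(r,n)$ that is a translate of $\Delta(r,m)$. So the number of vertices of $\Delta(r,n)$ is
\[
r^{n-1}+\sum_{m=1}^{r-1}\binom nm r^{n-m}V_m .
\]
The polytope $\Delta(r,1)$ is a point and $\Delta(r,2)\cong\fA$, so $V_1=V_2=0$. This gives $P_2=P_3=1$.

Let $r\ge4$ and $m=r-1$. By Proposition \ref{prop:vertex}(1), a vertex counted by $V_m$ has type $(2,\dots,2)$, and all its polystable bundles are sums of $r$ distinct line bundles. So these vertices are exactly the toral vertices.

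Fix a Wahl singularity with chain $b$. The $u_q$ form a basis of $\RR^m$, so signed permutations act freely on them. Hence there are $2^mm!$ sequences with the corresponding invariants, up to a common twist. A pair consisting of such a sequence and an element of $Z^m$ gives a vertex of $\bigsqcup_d\Delta_d$. Each vertex with chain $b$ arises $2^mw(b)$ times: there are $2^m$ translations taking it to a strict weight, and $w(b)$ semiorthogonal orders for each. So $\bigsqcup_d\Delta_d$ has $m!\,r^m/w(b)$ such vertices, equally divided among the $r$ polytopes. Therefore
\[
V_{r-1}=(r-1)!\;r^{r-2}\sum_b\frac1{w(b)},
\]
which gives the leading term of $P_r$. The number of summands is given by Lemma \ref{lem:wahl}.
\end{proof}

\section{Levels of extremal rays}\label{sec:level}

Adding coordinates equal to the identity embeds $\Delta(r,n)$ as a face of $\Delta(r,n')$ for $n'\ge n$, and it preserves levels. So Theorem \ref{thm:level}(1) follows from Theorem \ref{thm:faces} and Lemma \ref{lem:wahl}.

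For the upper bounds, we translate a vertex to a strict weight and use the notation $E_i,\rho_i,y_i,u_i,D$ and $s=m+1$ of Proposition \ref{prop:vertex}. If $m=0$ the level is $1$, so we assume $m\ge1$.

\subsection{Classes with two eigenvalues}

\begin{proof}[Proof of Theorem \ref{thm:level}(2)]
Let $T$ be the Gram matrix of $u_1,\dots,u_m$. It is positive definite, and it is tridiagonal by \eqref{eq:gram}. Since $E_i$ is stable, $\gamma_{ii}\le\rho_i^{-2}$.

Put $\lambda=1/\sqrt5$. Put $\beta_i=\varphi^{-2}$ if $\rho_i=1$, and $\beta_i=0$ otherwise. Let $B$ be the symmetric $m\times m$ matrix with $B_{ik}=\beta_{i+1}\cdots\beta_k$ for $i\le k$. It is positive definite, and $\det B=\prod_{i=2}^m(1-\beta_i^2)$. Since $y_1$ and $y_s$ lie in $[0,1]^m$,
\[
\tr(BT)=|y_s-y_1|^2+2\sum_{i=2}^m(1-\beta_i)\gamma_{ii}\le m+2\sum_{i=2}^m\frac{1-\beta_i}{\rho_i^2}.
\]
The eigenvalues of $\lambda BT$ are positive, so $\log\det(\lambda BT)\le\lambda\tr(BT)-m$. Since $D^2=\det T\cdot\prod\rho_i^2$, we get $2\log D<\sum_{i=1}^sf_i$, where
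\[
f_i=(\lambda-1-\log\lambda)+\frac{2\lambda(1-\beta_i)}{\rho_i^2}-\log(1-\beta_i^2)+2\log\rho_i .
\]
Here we have added positive terms for $i=1$ and $i=s$.

If $\rho_i=1$, the identities $1+2(1-\varphi^{-2})=\sqrt5$ and $1-\varphi^{-4}=\sqrt5\,\varphi^{-2}$ give $f_i=2\log\varphi$. If $\rho_i\ge2$, then $f_i<0.48+2\log\rho_i<2\rho_i\log\varphi$. Indeed, $2\rho\log\varphi-2\log\rho$ exceeds $0.53$ for $\rho=2,3$ and increases for $\rho\ge3$. Since $\sum\rho_i\le r$, we conclude that $D<\varphi^r$.
\end{proof}

\subsection{Arbitrary classes}

We write $[P]$ for $1$ if the statement $P$ holds and for $0$ otherwise. For a sequence $t_1,\dots,t_s$ in $\{1,\dots,p\}$ and $i<k\le s$, put
\[
\iota(i,k)=[t_i<t_k]+[t_k<t_s]-[t_i<t_s].
\]
Then $\iota(i,k)\ge0$ and $\iota(i,s)=0$.

\begin{lemma}\label{lem:returns}
The number of $i$ with $t_i\ne t_{i+1}$ is at most
\[
p-1+2\sum_{i<k<s}\frac{\iota(i,k)}{k-i}.
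\]
\end{lemma}

\begin{proof}
Call $(i,l)$ a return if $l\ge i+2$, $t_i=t_l$, and $t_k\ne t_i$ for $i<k<l$. Every change enters either a new value or the right end of a return. So the number of changes is at most $p-1$ plus the number of returns.

For a return $(i,l)$ and $i<k<l$,
\[
\iota(i,k)+\iota(k,l)=[t_i<t_k]+[t_k<t_l]=1.
\]
Average this over the $l-i-1$ values of $k$. Since $l-i-1\ge\max\{k-i,\,l-k\}$,
\[
1\le\sum_{i<k<l}\Big(\frac{\iota(i,k)}{k-i}+\frac{\iota(k,l)}{l-k}\Big).
\]
Each index is the left end of at most one return and the right end of at most one return. Summing over all returns gives the bound.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:level}(3)]
Choose independent random indices $t_{ij}$, where $t_{ij}=t$ with probability $\mu_{j,t}(E_i)/\rho_i$. By \eqref{eq:euler}, semiorthogonality says that
\[
\sum_j\Pr(t_{ij}<t_{kj})=1+\nu_i-\nu_k\qquad(i<k),
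\]
where $\nu_i=\deg E_i/\rho_i$. Let $\iota_j$ be the function $\iota$ of the sequence $t_{1j},\dots,t_{sj}$. For $i<k<s$ the slopes cancel, and $\sum_j\iota_j(i,k)$ has expectation $1$. Moreover
\[
\sum_{i<k\le m}\frac1{k-i}=m\Big(\frac12+\dots+\frac1m\Big)\le m\log m .
\]
By Lemma \ref{lem:returns}, the expected number of pairs $(i,j)$ with $t_{ij}\ne t_{i+1,j}$ is at most $m+2m\log m$. It is also at most $mn$.

The vector $y_i$ is the expectation of $([t_{ij}=t])_{j,\,t\ge2}$, and a change of one index alters at most two entries of this random vector. By convexity,
\[
\sum_{i=1}^m|u_i|^2\le m\Theta,\qquad\Theta:=\min\{2n,\ 2+4\log r\}.
\]
Hadamard's inequality and the inequality of arithmetic and geometric means give $|\det(u_1,\dots,u_m)|\le\Theta^{m/2}$. Since $\Theta\ge4$, we have $\rho_i\le\Theta^{(\rho_i-1)/2}$. Hence $D\le\Theta^{r/2}$.
\end{proof}

\subsection{Three points}

\begin{lemma}\label{lem:delete}
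Let $L_1,\dots,L_{r+1}$ be a full sequence of any type on $n$ points, and write $\delta=\sum c_iL_i$. If $c_q\ne0$, then $\Delta(r,n)$ has a vertex of level $|c_q|$.
\end{lemma}

\begin{proof}
The $L_i$ form an exceptional sequence on the weighted projective line. Mutate $L_q$ to the right past $L_{q+1},\dots,L_{r+1}$. The result is an exceptional object $X$ with $\chi(X,L_i)=0$ for $i\ne q$. Up to sign, its class is $L_q$ plus a combination of later members, so $\chi(X,L_q)=\pm1$. Since the category is hereditary, we may shift $X$ so that it is an indecomposable sheaf. Its rank is $\chi(X,\delta)=|c_q|$, so it is a vector bundle.

The classes $\delta$ and $L_i$, $i\ne q$, span $K_\RR$. Hence $e=\sum_{i\ne q}L_i$ is sincere, and $\theta=\chi(X,-)/|c_q|$ is the only functional that vanishes on these $L_i$ and has $\theta(\delta)=1$. By \eqref{eq:euler}, $\theta=\theta_\alpha$ with
\[
\alpha_{j,t}=\frac{\mu_{j,2}(X)+\dots+\mu_{j,t}(X)}{\rk X}.
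\]
These numbers form a weight, because the multiplicities of $X$ are nonnegative. By Lemma \ref{lem:face}, $\alpha$ is a vertex of $\Delta_d$, where $d=\deg e$. Its level is $|c_q|$ by \eqref{eq:level}, since $\chi(X,L_q)=\pm1$. A translation moves it to $\Delta(r,n)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:level}(3)]
We may take $n=3$. Consider a full sequence with a marked member $L_q$, and write $\delta=\sum c_iL_i$. Let $U_j$ be the sum of the $c_i$ with $i<q$ and $t_j(L_i)=t_j(L_q)$. Let $W_j$ be the same sum over $i>q$. All multiplicities of $\delta$ vanish, so
\[
U_j+c_q+W_j=0 .
\]
Blow up $L_q$ at $x_j$. The coefficients of the other members do not change. By the vanishing of the multiplicities at $\tau^\pm$, the coefficients of $L^-$ and $L^+$ are $-W_j$ and $-U_j$. If we mark $L^-$, then $U_j$ becomes $0$ and the other two $U_{j'}$ are unchanged. If we mark $L^+$, then $W_j$ becomes $0$ and the other two $W_{j'}$ are unchanged.

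Start at stage $0$ with $(\cO,\cO(1))$, and mark $\cO(1)$. At stage $h=0,1,2,\dots$, blow up the marked member at $x_j$, where $j\equiv h+1\pmod3$. Mark $L^-$ if $h$ is even, and $L^+$ if $h$ is odd. Write the coefficient of the marked member at stage $h$ as $(-1)^hR_h$. Put $z_j=W_j$ if $h$ is even, and $z_j=-U_j$ if $h$ is odd. In both cases the rules above become
\[
R_{h+1}=z_j,\qquad z_j\mapsto0,\qquad z_{j'}\mapsto z_{j'}+R_h\quad(j'\ne j).
\]
Initially $R_0=1$ and $z_1=z_2=z_3=0$. Hence $R_1=0$, $R_2=1$, and $R_{h+1}=R_{h-1}+R_{h-2}$ for $h\ge2$. As $R_2=R_3=R_4=1$, induction gives $R_h\ge\psi^{h-4}$ for $h\ge2$.

At stage $r-1$ the sequence has $r+1$ members. Lemma \ref{lem:delete} gives a vertex of $\Delta(r,3)$ of level $R_{r-1}\ge\psi^{r-5}$.
\end{proof}

\subsection{Generators and rigid local systems}

Call a prime divisor $Y$ on $\Par$ \textbf{rigid} if $h^0(\cO(cY))=1$ for all $c>0$. We use the following theorem of Belkale (\cite{Bel22}). A rigid prime divisor spans an extremal ray. Under strange duality, the rigid prime divisors of level $\ell$ correspond to the irreducible rigid unitary local systems of rank $\ell$ on $\PP^1\setminus\{x_1,\dots,x_n\}$ whose local monodromies have order dividing $r$.

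\begin{proof}[Proof of Corollary \ref{cor:main}]
A nonzero section on an extremal ray is a polynomial in those generators that lie on the same ray. So every extremal ray contains a generator, and its level is at least the level of the ray. Thus (1) follows from Theorem \ref{thm:level}.

Suppose that every line bundle on an extremal ray has at most one independent section. Take a nonzero section of least level on the ray. All components of its divisor lie on the ray, so this divisor is prime by minimality. By Theorem \ref{thm:known}(3), every other nonzero section on the ray is a power of it, up to a scalar. Hence the ray carries exactly one rigid prime divisor, and its level is the level of the ray.

This applies to the ray of any rigid prime divisor, so the upper bound in (2) follows from Theorem \ref{thm:level}(3). It also applies to the toral vertices, since their moduli spaces are points by Lemma \ref{lem:face}. Taking a toral vertex of level $F_{r-1}$ gives the lower bound.
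\end{proof}

\end{document}
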